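\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\title{The average $p$-torsion in class groups of superelliptic curves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rational $p$-torsion of the Jacobians of the curves $y^m=f(x)$ over a fixed, sufficiently large finite field of characteristic $p\nmid m$, for square-free $f$ of growing degree. This group splits according to the simple $\F_p[\mu_m]$-modules. For at least one module in each nontrivial dual pair, we show that the corresponding part has average size $2$, as the Cohen--Lenstra--Martinet heuristics predict. This covers every nontrivial module when $-1$ is a power of $p$ modulo $m$. The average is unchanged if we prescribe the number of points on the affine curve.
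\end{abstract}
\maketitle

\section{Introduction}

A basic question about a family of curves over a finite field $\F_q$ of characteristic $p$ is how their class groups are distributed. Conjectural answers come from the heuristics of Cohen and Lenstra \cite{CL}, Cohen and Martinet \cite{CM}, and Friedman and Washington \cite{FW}. At primes $\ell\ne p$, much has been proved with the genus going to infinity, for example for hyperelliptic curves \cite{EVW,LL} and for superelliptic curves \cite{Kim}. These proofs rest on the topology of Hurwitz spaces of tame covers, and they do not apply when $\ell=p$.

Cais, Ellenberg, and Zureick-Brown \cite{CEZB} gave a model of random $p$-divisible groups which predicts the Cohen--Lenstra distribution at $\ell=p$ as well. There are results for fixed genus and growing $q$ (see \cite{Achter}). For fixed $q$, the related questions of ordinarity and $a$-numbers have been studied for Artin--Schreier curves and for superelliptic curves in characteristic $2$ \cite{Sankar}, and for hyperelliptic curves in characteristic $3$ \cite{GTW}. The $3$-torsion of quadratic extensions can also be approached by counting cubic extensions \cite{BSW}. For $p\ge5$, we know of no published determination of the average $p$-torsion in a family of tame covers of growing genus over a fixed field.

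Here we compute such averages, in every characteristic, for superelliptic curves. Fix $m\ge2$ prime to $p$, and let $\cF_n$ be the set of square-free polynomials of degree $n$ in $\F_q[x]$. For $f\in\cF_n$, let $C_f$ be the smooth projective model of
$$y^m=f(x),$$
and let $J_f$ be its Jacobian, so that $J_f(\F_q)$ is the class group. Each $\zeta\in\mu_m(\Fb)$ gives an automorphism $[\zeta]\colon(x,y)\mapsto(x,\zeta y)$. For an orbit $O$ of multiplication by $p$ on the nonzero residues modulo $m$, the idempotent
$$\varepsilon_O=\frac1m\sum_{\zeta}\sum_{j\in O}\zeta^{-j}[\zeta]\in\F_p[\mu_m]$$
commutes with Frobenius. Writing $G_O(f)=\varepsilon_OJ_f(\F_q)[p]$, we have
$$J_f(\F_q)[p]=\bigoplus_O G_O(f).$$
We view $O$ as a subset of $\{1,\dots,m-1\}$, and call it \emph{low} if its least element is at most $m/2$. At least one of $O$ and $-O$ is low. All orbits are low if $-1$ is a power of $p$ modulo $m$, or if $p=2$.

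\begin{theorem}\label{T:avg}
Let $O$ be a low orbit, let $Q=p^{\#O}$, and let $q>(2Q)^{30mQ}$ be a power of $p$. Then
$$\lim_{n\to\infty}\frac{1}{\#\cF_n}\sum_{f\in\cF_n}\#G_O(f)=2.$$
\end{theorem}

When $q\equiv1\pmod m$, the number $\#G_O(f)-1$ counts the $\mu_m$-equivariant surjections from the class group to the simple module $\varepsilon_O\F_p[\mu_m]$. Theorem~\ref{T:avg} says that this moment has the predicted value $1$. If $m$ is prime and $p$ is a primitive root modulo $m$, there is only one orbit, and the whole group $J_f(\F_q)[p]$ has average size $2$.

One expects such moments to be independent of local conditions (see \cite{Wood} for the quadratic case). Let $\cF_{n,k}$ consist of the $f\in\cF_n$ for which $y^m=f(x)$ has exactly $k$ solutions in $\F_q^2$. Cheong, Wood, and Zaman \cite[Theorem 1.1]{CWZ} showed that $\#\cF_{n,k}/\#\cF_n$ tends to an explicit limit $\pi_k$.

\begin{theorem}\label{T:points}
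Let $O$ and $q$ be as in Theorem~\ref{T:avg}. If $\pi_k>0$, then
$$\lim_{n\to\infty}\frac{1}{\#\cF_{n,k}}\sum_{f\in\cF_{n,k}}\#G_O(f)=2.$$
\end{theorem}

\begin{corollary}\label{C:indiv}
Suppose that $q\equiv1\pmod m$ and that the hypotheses of Theorem~\ref{T:avg} hold for every orbit. Then
$$\liminf_{n\to\infty}\frac{\#\{f\in\cF_n : p\nmid\#J_f(\F_q)\}}{\#\cF_n}\ \ge\ 1-\sum_O\frac1{p^{\#O}-1}.$$
\end{corollary}

These results are only part of what the heuristics predict. We do not obtain higher moments, and so we do not determine the limiting distribution. We also do not treat orbits that are not low, or small fields such as $\F_p$.

All three statements are deduced from Theorem~\ref{T:main}, which allows a congruence condition on $f$ and has a power-saving error term. In Section~\ref{S:covers}, we express $\#G_O(f)$ as the number of solutions $\alpha$ of a system $T(\alpha,f)=\alpha$ of bounded degree. We then fix $\alpha$ and count $f$. Section~\ref{S:sing} shows that for most $\alpha$ the variety of such $f$ is smooth outside a set of codimension proportional to $n$. For this it is essential to write the system on the \emph{smallest} of the eigenspaces of $H^1(C_f,\cO)$ belonging to $O$. This is the eigenspace that bounds the $p$-rank in work of Bouw \cite{Bouw}. Like Poonen's sieve \cite{Poonen}, our argument exploits the fact that derivations kill $p$th powers. In Section~\ref{S:main}, we count points with the theorem of Hooley and Katz \cite{Hooley} and the Betti number bounds of Wan and Zhang \cite{WZ}. The strategy of playing a small singular locus against an exponential Betti number bound, for large fixed $q$, follows Sawin \cite{Sawin}.

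\section{Torsion from the affine model}\label{S:covers}

For the rest of the paper, we fix a low orbit $O$ of size $e$ and put $Q=p^e$. We assume that $n\ge 2mQ$. Let $j_0$ be the least element of $O$, and define $j_i\in O$ and integers $\nu_i$ by
$$pj_{i-1}=\nu_im+j_i\qquad(1\le i\le e).$$
Then $j_e=j_0$, and $j_i\ge j_0+1$ for $0<i<e$. Put
$$w=\frac{j_0}m\le\frac12,\qquad \kappa=(Q-1)w,\qquad g=\lceil wn\rceil-1,\qquad c=\Big\lfloor\frac{n}{2mQ}\Big\rfloor.$$
We have $\kappa=\sum_i\nu_ip^{e-i}$. Since $j_0\le j_{e-1}<m$, we have $1\le\nu_e\le p-1$, so $p\nmid\kappa$. Also $3c\le g<n/2$.

We work in $\Fb((1/x))$. The degree of a series is the largest exponent of $x$ occurring in it, and $O(x^d)$ denotes a series of degree at most the real number $d$. We identify $\A^g$ with the space of series $\alpha=\alpha_1x^{-1}+\dots+\alpha_gx^{-g}$, and $\A^{n+1}$ with the space of polynomials $f$ of degree at most $n$. Define $T(\alpha,f)\in\A^g$ by
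$$\alpha^Qf^\kappa=(\text{polynomial})+T(\alpha,f)+O(x^{-wn}).$$
The coordinates of $T$ are forms over $\F_p$ of degree $Q$ in $\alpha$ and degree $\kappa$ in $f$.

\begin{lemma}\label{L:model}
For $f\in\cF_n$, we have $\#G_O(f)=\#\{\alpha\in\A^g(\F_q): T(\alpha,f)=\alpha\}$.
\end{lemma}

\begin{proof}
By class field theory and the Artin--Schreier sequence, $\operatorname{Hom}(J_f(\F_q),\F_p)$ is the group of elements of $H^1(C_f,\cO)$ fixed by the $p$th power map $F$. This identification respects endomorphisms of $J_f$ over $\F_q$. The idempotent $\varepsilon_O$ lifts to an idempotent of $\Z_p[\mu_m]$ commuting with Frobenius, so $G_O(f)$ has the same order as $\varepsilon_O(J_f(\F_q)/p)$. Thus we must count the $F$-fixed elements of $\varepsilon_OH^1(C_f,\cO)$.

As $f$ is square-free, the affine model is smooth, with coordinate ring $\bigoplus_{j=0}^{m-1}y^j\F_q[x]$. An element $y^j\varphi$ with $\varphi\in\F_q((1/x))$ is integral above infinity exactly when $\deg\varphi\le-jn/m$. Hence
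$$\varepsilon_OH^1(C_f,\cO)=\bigoplus_{j\in O}y^jE_j,\qquad E_j=\F_q((1/x))\big/\big(\F_q[x]+O(x^{-jn/m})\big).$$
We have $F(y^{j_{i-1}}\varphi)=y^{j_i}\varphi^pf^{\nu_i}$, so $F$ permutes the summands cyclically. A fixed element is determined by its component $\alpha\in E_{j_0}=\A^g(\F_q)$, and the only condition on $\alpha$ is that $F^e$ fix it. Finally, $F^e\alpha=T(\alpha,f)$.
\end{proof}

We will need to discard those $\alpha$ that are close to rational functions of small degree. Let $\cR\subset\A^g$ be the set of $\alpha$ for which there is a nonzero polynomial $U$ of degree at most $c$ with
$$U\alpha=(\text{polynomial})+O(x^{c-wn}).$$
This is a linear condition on $U$. So $\cR$ is closed, and $U$ can be chosen over $\F_q$ when $\alpha$ is defined over $\F_q$. For fixed $U$, it consists of $g-c$ linear conditions on $\alpha$, which are independent because multiplication by $U$ is surjective on $\Fb((1/x))$. Therefore
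\begin{equation}\label{E:R}
\dim\cR\le2c\qquad\text{and}\qquad\#\cR(\F_q)\le q^{2c+1}.
\end{equation}

\begin{lemma}\label{L:rational}
If $f\in\cF_n$, $\alpha\in\cR$, and $T(\alpha,f)=\alpha$, then $\alpha=0$.
\end{lemma}

\begin{proof}
Take $U$ as above, of degree $d\le c$. Write $\alpha=v+\epsilon$, where $Uv$ is a polynomial and $\deg\epsilon\le c-d-wn$. For some polynomial $P$, we have
$$v^Qf^\kappa-v-P=\epsilon-\epsilon^Qf^\kappa+O(x^{-wn}).$$
The right side has degree at most $Q(c-d)-wn<-Qd$. The left side is a polynomial divided by $U^Q$. So both sides vanish.

If $v$ had a finite pole of order $t\ge1$, then $v^Qf^\kappa$ would have a pole there of order at least $Qt-\kappa>t$, as $f$ is square-free. So $v$ is a polynomial. If $\deg\epsilon=t-wn$ with $t>0$, then $\epsilon^Qf^\kappa$ would have degree $Qt-wn$, larger than that of the other terms on the right. So $\epsilon=O(x^{-wn})$, and $\alpha=0$.
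\end{proof}

\section{Singular points at infinity}\label{S:sing}

For fixed $\alpha$, the highest degree part of the system $T(\alpha,f)=\alpha$ is $T(\alpha,f)=0$. Write $d_fT$ for the differential of $T$ with respect to $f$, and define the closed set
$$\Sigma=\{(\alpha,f)\in\A^g\times\A^{n+1}: T(\alpha,f)=0\text{ and $d_fT$ is not surjective}\}.$$
In this section we work over $\Fb$ and prove the following bound.

\begin{proposition}\label{P:sing}
The part of $\Sigma$ on which $\alpha\notin\cR$ has dimension at most $n+2-c$.
\end{proposition}

Let $f\ne0$ have degree $N\le n$, and let $\mu_a$ be its order of vanishing at $a\in\Fb$. Put
$$\beta_0=\alpha,\qquad\beta_i=\beta_{i-1}^pf^{\nu_i}\quad(1\le i\le e),$$
so that $\beta_e=\alpha^Qf^\kappa$. We say that $\beta_i$ is \emph{trivial} if it has a decomposition
\begin{equation}\label{E:triv}
\beta_i=v+\epsilon,\qquad v\in\Fb(x),\quad\operatorname{ord}_av\ge-\frac{j_i\mu_a}m\ \text{ for all }a\in\Fb,\quad\deg\epsilon\le-\frac{j_iN}m.
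\end{equation}
(Geometrically, $y^{j_i}\beta_i$ vanishes in $H^1(\cO)$ of the normalization of $y^m=f(x)$.) For $i\ge1$, we have $\beta_i'=\nu_i\beta_if'/f$, and so a decomposition \eqref{E:triv} gives a rational function
\begin{equation}\label{E:eta}
\eta:=v'-\nu_iv\frac{f'}f=-\Big(\epsilon'-\nu_i\epsilon\frac{f'}f\Big),\qquad\deg\eta\le\deg\epsilon-1.
\end{equation}

\begin{lemma}\label{L:descend}
If $\eta=0$, then $v=v_0^pf^{\nu_i}$ for some $v_0\in\Fb(x)$, and $\beta_{i-1}$ is trivial, with decomposition $v_0+(\beta_{i-1}-v_0)$.
\end{lemma}

\begin{proof}
The function $v/f^{\nu_i}$ has derivative zero, so it is a $p$th power $v_0^p$. Then $(\beta_{i-1}-v_0)^p=\epsilon/f^{\nu_i}$. Both required inequalities follow from $j_i/m+\nu_i=pj_{i-1}/m$.
\end{proof}

\begin{lemma}\label{L:last}
If $(\alpha,f)\in\Sigma$ and $f\ne0$, then $\beta_{e-1}$ is trivial. Moreover, the rational function $v_0$ in its decomposition can be chosen so that $v_0^pf^{\nu_e}$ is a polynomial.
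\end{lemma}

\begin{proof}
Since $T(\alpha,f)=0$, we have $\beta_e=v+\epsilon$ with $v$ a polynomial and $\deg\epsilon\le-g-1$. This is a decomposition as in \eqref{E:triv}.

Every linear form on $\A^g$ is given by multiplying by a polynomial $h$ of degree at most $g-1$ and taking the coefficient of $x^{-1}$. As $d_fT$ is not surjective and $p\nmid\kappa$, there is such an $h\ne0$ for which $h\alpha^Qf^{\kappa-1}\varphi$ has no $x^{-1}$ term for any polynomial $\varphi$ of degree at most $n$. In other words,
$$h\beta_e/f=v_1+\epsilon_1,$$
with $v_1$ a polynomial and $\deg\epsilon_1\le-n-2$. The polynomial $hv-fv_1=f\epsilon_1-h\epsilon$ has negative degree, so $hv=fv_1$. Hence $h\eta=hv'-\nu_ev_1f'$ is a polynomial. It has negative degree by \eqref{E:eta}, so $\eta=0$, and Lemma~\ref{L:descend} applies.
\end{proof}

Next we show that it is rare for the sequence $\beta_i$ to become trivial at an intermediate step.

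\begin{lemma}\label{L:middle}
Fix $\alpha$ and $i\ge1$. The set of $f\ne0$ for which $\beta_i$ is trivial and $\beta_{i-1}$ is not has dimension at most $n(1-j_i/m)+2$.
\end{lemma}

\begin{proof}
Write $j=j_i$ and $\nu=\nu_i$. We may fix the multiplicities of the roots, and parametrize
$$f=b\prod_{l=1}^r(x-a_l)^{\mu_l}$$
by $b\ne0$ and distinct $a_1,\dots,a_r$. Put $t_l=\lfloor j\mu_l/m\rfloor$, $u=\prod(x-a_l)^{t_l}$, and $R=\prod(x-a_l)$. Let $P$ be the polynomial part of $u\beta_i$, and put $v=P/u$ and $\epsilon=\beta_i-v$. Then $\beta_i$ is trivial exactly when $\deg\epsilon\le-jN/m$. This is a closed condition on the parameters, and the same holds for $\beta_{i-1}$. So the set in question corresponds to a locally closed subvariety $Y$, and it suffices to bound its tangent spaces.

Let $\partial$ be a tangent vector at a point of $Y$, acting on series coefficientwise. It kills $\beta_{i-1}^p$, so
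$$\xi:=\partial v-\nu v\frac{\partial f}f=-\Big(\partial\epsilon-\nu\epsilon\frac{\partial f}f\Big),\qquad\deg\xi\le-\frac{jN}m.$$
We compute
\begin{align*}
u\eta&=P'-P\sum_l\frac{t_l+\nu\mu_l}{x-a_l},\\
u\xi&=\partial P-\nu P\frac{\partial b}b+P\sum_l\frac{(t_l+\nu\mu_l)\,\partial a_l}{x-a_l}.
\end{align*}
Thus $A=uR\eta$ and $B=uR\xi$ are polynomials satisfying
\begin{equation}\label{E:AB}
B(a_l)=-A(a_l)\,\partial a_l\qquad(1\le l\le r).
\end{equation}
We have $\deg A\le\rho-1$ and $\deg B\le\rho$, where
$$\rho=\sum_l\Big(t_l+1-\frac{j\mu_l}m\Big)\le\sum_l\mu_l\Big(1-\frac jm\Big)\le n\Big(1-\frac jm\Big).$$

The polynomial $A$ does not depend on $\partial$, and it is nonzero by Lemma~\ref{L:descend}. Suppose it vanishes at exactly $z$ of the $a_l$, so that $z\le\rho-1$. By \eqref{E:AB}, $B$ vanishes at these points too, and so it lies in a space of dimension at most $\rho+1-z$. Again by \eqref{E:AB}, $B$ determines $\partial a_l$ at all the other roots. So $\partial$ is determined linearly by $B$, $\partial b$, and $z$ of the $\partial a_l$. The tangent space therefore has dimension at most $\rho+2$.
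\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sing}]
The pairs with $f=0$ have dimension at most $g\le n+2-c$. For the others, $\beta_{e-1}$ is trivial by Lemma~\ref{L:last}. There are two cases.

Suppose first that $\beta_0$ is not trivial. Then Lemma~\ref{L:middle} applies for some $0<i<e$. Since $j_i\ge j_0+1$, these pairs have dimension at most
$$g+n\Big(1-\frac{j_0+1}m\Big)+2\le n+2-\frac nm\le n+2-c.$$

Now suppose that $\beta_0=\alpha=v+\epsilon$ is trivial. Let $f$ have $r$ distinct roots, with multiplicities $\mu_l$, and let $s_l\ge0$ be the order of the pole of $v$ at the $l$th root. We may assume that
\begin{equation}\label{E:half}
\mu_l\ge2s_l+1.
\end{equation}
Indeed, $s_l\le w\mu_l$, which is enough if $w<1/2$. If $w=1/2$, then $p$ is odd, $e=1$, and $\nu_1=(p-1)/2$, and Lemma~\ref{L:last} lets us take $ps_l\le\nu_1\mu_l$.

Put $s=\sum s_l$ and $\mu_\infty=n-N$. Taking $U$ to be the denominator of $v$, we see that $\alpha\notin\cR$ forces $s+w\mu_\infty>c$. Fix the $\mu_l$ and $s_l$. Then $(\alpha,f)$ is determined by the leading coefficient and roots of $f$, the polar parts of $v$, and the coefficients of $\epsilon$ with exponents in $(-wn,-wN]$. By \eqref{E:half}, we have $r+s\le N-s$. So the number of parameters is at most
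$$1+r+s+(w\mu_\infty+1)\le n+2-s-(1-w)\mu_\infty\le n+2-c.\qedhere$$
\end{proof}

\section{Main Theorem}\label{S:main}

\begin{theorem}\label{T:main}
Let $O$ be a low orbit, $Q=p^{\#O}$, and $q$ any power of $p$. Fix $a,M\in\F_q[x]$ with $M\ne0$. Then, as $n\to\infty$,
$$\sum_{\substack{f\in\cF_n\\ f\equiv a\ (\mathrm{mod}\ M)}}\big(\#G_O(f)-2\big)\ll n\,(2Q)^{3n}\,q^{\,n-n/(10mQ)},$$
where the implied constant depends only on $q$, $m$, and $M$.
\end{theorem}

\subsection{Notation}
Let $L\subset\A^{n+1}$ be an affine subspace over $\F_q$ of codimension $t\le c/2$. Let $L_0$ be the parallel linear subspace, defined by independent linear forms $\lambda_1,\dots,\lambda_t$. Put
$$\Sigma_L=\{(\alpha,f): T(\alpha,f)=0\text{ and $d_fT|_{L_0}$ is not surjective}\}.$$
We write $\Sigma(\alpha)$ and $\Sigma_L(\alpha)$ for the fibers over $\alpha$. For any $f\in\A^{n+1}(\F_q)$, let
$$W(f)=\#\{\alpha\in\A^g(\F_q)\setminus\cR: T(\alpha,f)=\alpha\}.$$
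By Lemmas~\ref{L:model} and~\ref{L:rational}, we have $W(f)=\#G_O(f)-1$ for $f\in\cF_n$.

The \emph{degree} of a closed subset of affine space over $\Fb$ is the sum of the degrees of its irreducible components. By B\'ezout's inequality, it is at most the product of the degrees of a set of defining equations. It does not increase when we intersect with an affine subspace or take the closure of a linear projection \cite{Heintz}. A closed set of dimension $d$ and degree $\Delta$ has at most $\Delta q^d$ points with coordinates in $\F_q$ \cite{LR}.

\subsection{Lemmas}
We first extend Proposition~\ref{P:sing} to $L$, using the standard argument that bounds the tangencies of a complete intersection (cf.\ \cite{FL}).

\begin{lemma}\label{L:slice}
The part of $\Sigma_L$ on which $\alpha\notin\cR$ has dimension at most $\Theta:=n+2-c+t$.
\end{lemma}

\begin{proof}
The map $d_fT|_{L_0}$ fails to be surjective exactly when there is a linear form $h\ne0$ on $\A^g$ with
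\begin{equation}\label{E:tangent}
h\circ d_fT=\sigma_1\lambda_1+\dots+\sigma_t\lambda_t
\end{equation}
for some scalars $\sigma_i$.

Suppose $\kappa\ge2$, and fix $\alpha$. Then $\Sigma(\alpha)$ is a cone containing $0$, say of dimension $s$. Choose a linear subspace $H\subset\A^{n+1}$ of codimension $s$ meeting it only in $0$. Consider the projective variety of pairs $([f],[h])\in\PP(H)\times\PP^{g-1}$ satisfying $T(\alpha,f)=0$ and \eqref{E:tangent}. On it, the $\sigma_i$ are $t$ sections of the ample bundle $\cO(\kappa-1,1)$ with no common zero. So it has dimension at most $t-1$. Hence the cone $\Sigma_L(\alpha)\cap H$ has dimension at most $t$, and $\dim\Sigma_L(\alpha)\le\dim\Sigma(\alpha)+t$. The lemma now follows from Proposition~\ref{P:sing}.

Suppose $\kappa=1$. Then $d_fT$ depends only on $\alpha$. Let $B$ and $B_L$ be the cones of $\alpha$ for which $d_fT$ and $d_fT|_{L_0}$, respectively, are not surjective. For $\alpha\in B$, the linear space $\Sigma(\alpha)=\Sigma_L(\alpha)$ has dimension at least $n+2-g$. So Proposition~\ref{P:sing}, \eqref{E:R}, and $3c\le g$ give $\dim B\le g-c$. The argument above, applied to pairs $([\alpha],[h])$ and the bundle $\cO(Q,1)$, gives $\dim B_L\le g-c+t$. The fibers of $\Sigma_L$ over $B_L\setminus B$ have dimension $n+1-g$, so that part has dimension less than $\Theta$. The part over $B\setminus\cR$ is bounded by Proposition~\ref{P:sing}.
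\end{proof}

Let $s(\alpha)=\dim\Sigma_L(\alpha)$, with $s(\alpha)=0$ if this fiber is empty.

\begin{lemma}\label{L:few}
For each $s\ge0$, the number of $\alpha\in\A^g(\F_q)\setminus\cR$ with $s(\alpha)=s$ is at most $(2Q)^{2n}q^{\Theta-s}$.
\end{lemma}

\begin{proof}
The case $s=0$ holds because $g\le\Theta$, so let $s\ge1$. The triples $(\alpha,f,h)$ with $T(\alpha,f)=0$ and $h\circ d_fT|_{L_0}=0$ are defined by at most $2n$ equations of degree at most $2Q$. The closed set $\Sigma_L$ is the union of the closures of the projections of the components not contained in $h=0$. So it has degree at most $(2Q)^{2n}$.

Let $Z$ be the union of the components of $\Sigma_L$ not contained in $\cR\times\A^{n+1}$. By Lemma~\ref{L:slice}, we have $\dim Z\le\Theta$. A general affine subspace $H\subset\A^{n+1}$ over $\Fb$ of codimension $s$ meets $\Sigma_L(\alpha)$ for each of the finitely many $\alpha$ being counted. It also satisfies $\dim\big(Z\cap(\A^g\times H)\big)\le\Theta-s$. Projecting to $\A^g$, we find that these $\alpha$ lie in a closed set of dimension at most $\Theta-s$ and degree at most $(2Q)^{2n}$.
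\end{proof}

Let $X_\alpha=\{f\in L: T(\alpha,f)=\alpha\}$. Its expected dimension is $D=n+1-t-g$.

\begin{lemma}\label{L:fiber}
For $\alpha\in\A^g(\F_q)$ and $s=s(\alpha)$, we have
$$\big|\#X_\alpha(\F_q)-q^D\big|\le(2Q)^{n+1}\big(q^{(D+s+1)/2}+q^s\big).$$
\end{lemma}

\begin{proof}
In the projective closure of $L$, with homogenizing coordinate $z$, let $\overline X$ be defined by $T(\alpha,f)=z^\kappa\alpha$. Let $X_\infty$ be its intersection with $z=0$. The cone over $X_\infty$ is $\{f\in L_0:T(\alpha,f)=0\}$, which is smooth of dimension $D$ outside $\Sigma_L(\alpha)$. So $\dim\overline X\le\max(D,s)$. If $s\ge D-1$, the lemma follows from $\#X_\alpha(\F_q)\le\kappa^gq^{\max(D,s)}$.

Now let $s\le D-2$. Then $X_\infty$ and $\overline X$ are complete intersections of dimensions $D-1$ and $D$. The singular locus of $X_\infty$ has dimension at most $s-1$. Since $\overline X$ is smooth at the smooth points of $X_\infty$, the singular locus of $\overline X$ has dimension at most $s$. We use two facts about $\ell$-adic cohomology over $\Fb$, where $\ell\ne p$.
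\begin{enumerate}
\item If $Y\subset\PP^N$ is a complete intersection of dimension $d$ whose singular locus has dimension at most $\sigma$, with $\sigma\ge-1$, then $H^i(\PP^N,\Q_\ell)\to H^i(Y,\Q_\ell)$ is an isomorphism for $d+\sigma+1<i\le2d$. See Katz's appendix to \cite{Hooley}, or \cite[Section 3]{GL}.
\item If $Y\subset\A^N$ is defined by $r$ equations of degree at most $d$ and has dimension $N-r$, then $\sum_i\dim H^i_c(Y,\Q_\ell)\le\binom{N-1}{r-1}(d+1)^N$. See \cite[Section 1.2]{WZ}.
\end{enumerate}
Apply (1) to $\overline X$ and $X_\infty$. The long exact sequence for $X_\alpha=\overline X\setminus X_\infty$ gives $H^{2D}_c(X_\alpha)=\Q_\ell(-D)$, and $H^i_c(X_\alpha)=0$ for $D+s+1<i<2D$. By (2), the sum of the Betti numbers of $X_\alpha$ is at most $(2\kappa+2)^{n+1}\le(2Q)^{n+1}$. The trace formula and Deligne's bound \cite{Deligne} finish the proof.
\end{proof}

We can now average $W$ over $L$.

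\begin{lemma}\label{L:average}
Uniformly in $L$, we have
$$\sum_{f\in L(\F_q)}\big(W(f)-1\big)\ll n\,(2Q)^{3n}q^{n-c/2}.$$
\end{lemma}

\begin{proof}
Since $\#L(\F_q)=q^{g+D}$, the sum equals
$$\sum_{\alpha\in\A^g(\F_q)\setminus\cR}\big(\#X_\alpha(\F_q)-q^D\big)-q^D\,\#\cR(\F_q).$$
By \eqref{E:R} and $3c\le g$, we have $q^D\,\#\cR(\F_q)\le q^{n+2-c}$. Let $N_s$ be the number bounded in Lemma~\ref{L:few}. We also have $N_s\le q^g$, and the geometric mean of the two bounds is $(2Q)^nq^{(g+\Theta-s)/2}$. Therefore
$$N_s\,q^{(D+s+1)/2}\le(2Q)^nq^{n+2-c/2}\qquad\text{and}\qquad N_s\,q^s\le(2Q)^{2n}q^{\Theta}\le(2Q)^{2n}q^{n+2-c/2}.$$
Now apply Lemma~\ref{L:fiber} and sum over $0\le s\le n+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
It remains to sieve for square-free $f$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
For monic $b\in\F_q[x]$, let $S_b$ be the set of $f\in\F_q[x]$ of degree $n$ with $f\equiv a\pmod M$ and $b^2\mid f$. With $\mu$ denoting the M\"obius function, the sum in the theorem is
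$$\sum_b\mu(b)\sum_{f\in S_b}\big(W(f)-1\big).$$

Suppose $\deg b\le c/5$. Sorting by the leading coefficient, we write $S_b$ as a disjoint union of at most $q-1$ affine subspaces. Each has codimension at most $1+\deg M+2c/5$, which is at most $c/2$ for large $n$. There are at most $2q^{c/5}$ such $b$. By Lemma~\ref{L:average}, their total contribution is $\ll n(2Q)^{3n}q^{n-3c/10}$.

For the other $b$, we use the bound $W(f)\le Q^g$. This follows from B\'ezout's inequality, since the equations $T(\alpha,f)-\alpha=0$ have Jacobian matrix $-I$ in $\alpha$, and so have only isolated solutions. The contribution of these $b$ is at most
$$Q^g\sum_{\deg b>c/5}q^{n+1-2\deg b}\ll Q^nq^{n-c/5}.$$
As $c>n/(2mQ)-1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:avg} and \ref{T:points} and Corollary~\ref{C:indiv}]
If $q>(2Q)^{30mQ}$, the bound in Theorem~\ref{T:main} is $\ll q^{(1-\delta)n}$ for some $\delta>0$. Since $\#\cF_n=(q-1)(q^n-q^{n-1})$, the case $M=1$ gives Theorem~\ref{T:avg}.

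The number of solutions of $y^m=f(x)$ in $\F_q^2$ depends only on $f$ modulo $M=x^q-x$. Summing Theorem~\ref{T:main} over the residue classes with $k$ solutions, and using $\#\cF_{n,k}\sim\pi_k\#\cF_n$, we get Theorem~\ref{T:points}.

Finally, if $q\equiv1\pmod m$, then $G_O(f)$ is a vector space over the field $\varepsilon_O\F_p[\mu_m]$, which has $p^{\#O}$ elements. By Theorem~\ref{T:avg} and Markov's inequality, the $f$ with $G_O(f)\ne0$ have upper density at most $1/(p^{\#O}-1)$. Summing over $O$ gives the corollary.
\end{proof}

\begin{thebibliography}{CEZB13}

\bibitem[Ach14]{Achter}
Jeff Achter.
\newblock The distribution of torsion subschemes of abelian varieties.
\newblock 2014. arXiv:1404.1809.

\bibitem[Bou01]{Bouw}
Irene~I. Bouw.
\newblock The $p$-rank of ramified covers of curves.
\newblock {\em Compositio Math.}, 126:295--322, 2001.

\bibitem[BSW15]{BSW}
Manjul Bhargava, Arul Shankar, and Xiaoheng Wang.
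\newblock Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces.
\newblock 2015. arXiv:1512.03035.

\bibitem[CEZB13]{CEZB}
Bryden Cais, Jordan~S. Ellenberg, and David Zureick-Brown.
\newblock Random Dieudonn\'e modules, random $p$-divisible groups, and random curves over finite fields.
\newblock {\em J. Inst. Math. Jussieu}, 12:651--676, 2013.

\bibitem[CL84]{CL}
Henri Cohen and Hendrik~W. Lenstra, Jr.
\newblock Heuristics on class groups of number fields.
\newblock In {\em Number theory, Noordwijkerhout 1983}, Lecture Notes in Math. 1068, pages 33--62. Springer, 1984.

\bibitem[CM90]{CM}
Henri Cohen and Jacques Martinet.
\newblock \'Etude heuristique des groupes de classes des corps de nombres.
\newblock {\em J. Reine Angew. Math.}, 404:39--76, 1990.

\bibitem[CWZ15]{CWZ}
GilYoung Cheong, Melanie~Matchett Wood, and Azeem Zaman.
\newblock The distribution of points on superelliptic curves over finite fields.
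\newblock {\em Proc. Amer. Math. Soc.}, 143:1365--1375, 2015.

\bibitem[Del80]{Deligne}
Pierre Deligne.
\newblock La conjecture de Weil. II.
\newblock {\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[EVW16]{EVW}
Jordan~S. Ellenberg, Akshay Venkatesh, and Craig Westerland.
\newblock Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields.
\newblock {\em Ann. of Math.}, 183:729--786, 2016.

\bibitem[FL81]{FL}
William Fulton and Robert Lazarsfeld.
\newblock Connectivity and its applications in algebraic geometry.
\newblock In {\em Algebraic geometry (Chicago, 1980)}, Lecture Notes in Math. 862, pages 26--92. Springer, 1981.

\bibitem[FW89]{FW}
Eduardo Friedman and Lawrence~C. Washington.
\newblock On the distribution of divisor class groups of curves over a finite field.
\newblock In {\em Th\'eorie des nombres (Quebec, 1987)}, pages 227--239. de Gruyter, 1989.

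\bibitem[GL02]{GL}
Sudhir~R. Ghorpade and Gilles Lachaud.
\newblock \'Etale cohomology, Lefschetz theorems and number of points of singular varieties over finite fields.
\newblock {\em Mosc. Math. J.}, 2:589--631, 2002.

\bibitem[GTW24]{GTW}
Derek Garton, Jeffrey~Lin Thunder, and Colin Weir.
\newblock The distribution of $a$-numbers of hyperelliptic curves in characteristic three.
\newblock Preprint, 2024.

\bibitem[Hei83]{Heintz}
Joos Heintz.
\newblock Definability and fast quantifier elimination in algebraically closed fields.
\newblock {\em Theoret. Comput. Sci.}, 24:239--277, 1983.

\bibitem[Hoo91]{Hooley}
Christopher Hooley.
\newblock On the number of points on a complete intersection over a finite field.
\newblock {\em J. Number Theory}, 38:338--358, 1991. With an appendix by Nicholas M. Katz.

\bibitem[Kim26]{Kim}
Hyun~Jong Kim.
\newblock Cohen--Lenstra heuristics and vanishing of zeta functions for superelliptic curves over finite fields.
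\newblock 2026. arXiv:2610.16112.

\bibitem[LL24]{LL}
Aaron Landesman and Ishan Levy.
\newblock The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces.
\newblock 2024. arXiv:2410.22210.

\bibitem[LR15]{LR}
Gilles Lachaud and Robert Rolland.
\newblock On the number of points of algebraic sets over finite fields.
\newblock {\em J. Pure Appl. Algebra}, 219:5117--5136, 2015.

\bibitem[Poo04]{Poonen}
Bjorn Poonen.
\newblock Bertini theorems over finite fields.
\newblock {\em Ann. of Math.}, 160:1099--1127, 2004.

\bibitem[San19]{Sankar}
Soumya Sankar.
\newblock Proportion of ordinarity in some families of curves over finite fields.
\newblock Preprint, 2019.

\bibitem[Saw21]{Sawin}
Will Sawin.
\newblock Square-root cancellation for sums of factorization functions over short intervals in function fields.
\newblock {\em Duke Math. J.}, 170:997--1026, 2021.

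\bibitem[Woo17]{Wood}
Melanie~Matchett Wood.
\newblock Cohen--Lenstra heuristics and local conditions.
\newblock 2017. arXiv:1710.01350.

\bibitem[WZ25]{WZ}
Daqing Wan and Dingxin Zhang.
\newblock Betti number bounds for varieties and exponential sums.
\newblock 2025. arXiv:2501.12623.

\end{thebibliography}

\end{document}
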